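\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Non-Gibbsian states of Ising ferromagnets]{Non-Gibbsian and time-periodic
states of ferromagnetic stochastic Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Holley and Stroock proved that in dimensions one and two all stationary measures
of a finite range stochastic Ising model are Gibbs measures, whether or not the
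interaction is translation invariant. The same has been expected in higher
dimensions. We show that it fails in high dimension even for ferromagnets, whose
dynamics is monotone as well as reversible. We construct a subgraph of $\Z^d$ on
which the Glauber dynamics of the ordinary Ising model, with unit couplings and
no external field, has at all low temperatures a non-Gibbsian stationary measure
and periodic orbits of every large period.
\end{abstract}
\maketitle

\section{Introduction}

Consider spins $\sigma(z)\in\{-1,+1\}$, $z\in\Z^d$, interacting through bounded
nearest neighbour couplings $J_{zz'}$ at inverse temperature $\beta$. The
stochastic Ising model, or heat-bath Glauber dynamics, is the Markov process in
which the spin at $z$ is reversed at rate
\begin{equation}\label{rates}
c(z,\sigma)=\Big(1+\exp\Big(2\beta\sigma(z)\sum_{z'}J_{zz'}\sigma(z')\Big)\Big)^{-1}.
\end{equation}
Write $(P_t)_{t\ge0}$ for its semigroup. The reversible measures of this process
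are exactly the Gibbs measures; see \cite[Section IV.2]{Lig}. On a finite graph
there are no other stationary measures, and it is a basic question whether this
remains true in infinite volume.

The known positive answers rest on the decay of free energy. Holley \cite{Hol}
treated translation invariant measures for translation invariant interactions.
Holley and Stroock \cite{HS} proved that for $d\le2$ every stationary measure is
Gibbs, with no invariance assumption on either the measure or the finite range
interaction. In the same dimensions, and again without translation invariance,
Jahnel and K\"oppl \cite{JKo} excluded non-constant periodic orbits
$t\mapsto\nu P_t$. Marcovici and Taati \cite{MT} recently proved ergodicity in
all dimensions for positive-rate systems with a stationary Bernoulli measure.

However, for $d\ge3$ the free energy entering a large box through its boundary
is no longer under control. Whether non-Gibbsian stationary measures exist there
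is recorded as open in \cite[Section 1.2]{LT}, and both \cite{JKo} and \cite{LT}
expect the low-dimensional picture to persist; see also \cite[Question 1]{MT}.
The closest negative result is due to Lammers and Toninelli \cite{LT}, who found
a non-reversible stationary measure for an Ising ferromagnet on a regular tree.
Their graph is non-amenable, and their couplings tend to infinity, so that a
spin follows the majority of its children and hardly feels its parent. Periodic
orbits on $\Z^3$ were constructed in \cite{JKu}, for a dynamics which is not
reversible.

Here we show that neither non-amenability nor unbounded couplings are needed,
and that reversibility and monotonicity together do not prevent oscillations.
The Ising model \emph{on a graph $G$} means $J=1$ on the edges of $G$ and $J=0$
elsewhere. Our main result is as follows.

\begin{theorem}\label{main}
There exist $d_0,\beta_0<\infty$ and a connected subgraph $G$ of $\Z^{d_0}$ with
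the following property. For every $\beta\ge\beta_0$ and every $T\ge T_0(\beta)$,
the stochastic Ising model on $G$ admits a probability measure $\nu$ such that
$$\nu P_{2T}=\nu\ne\nu P_T.$$
Moreover, the stationary measure $\bar\nu=(2T)^{-1}\int_0^{2T}\nu P_t\,dt$
satisfies
\begin{equation}\label{negative}
\bar\nu(f\,P_Tf)\le-9/10
\end{equation}
for a local function $f$ with $|f|\le1$. In particular, $\bar\nu$ is neither
reversible nor Gibbs.
\end{theorem}

Putting independent fair spins on the remaining sites gives the following
statement.

\begin{corollary}
For every $d\ge d_0$ there are nearest neighbour couplings $J\in\{0,1\}$ on
$\Z^d$ such that, for all $\beta\ge\beta_0$, the dynamics \eqref{rates} has a
non-Gibbsian stationary measure and a non-constant periodic orbit. Thus the
theorems of \cite{HS} and \cite{JKo} do not extend to these dimensions, even for
attractive systems.
\end{corollary}

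We add some remarks on the scope of the theorem and on its proof.

\begin{remark}
The dimension $d_0$ is an absolute constant which we have not tried to optimise,
and we make no claim for $3\le d<d_0$. Our couplings are not translation
invariant, which is allowed in \cite{HS,JKo}. The question for the homogeneous
Ising model on the full lattice $\Z^d$ is not decided here.
\end{remark}

\begin{remark}
Informally, $G$ is a $6$-ary tree whose edges are long strips, called wires. A
wire at level $n$ has height $n$ and length exponential in $n$, which leaves
room for the tree in $\Z^{d_0}$. Domain walls travel along the wires towards the
root, and a junction emits a wall when four of its six inputs agree. Three
square waves in different phases then produce a square wave of three times the
frequency. Hence ever slower oscillations far away can sustain a fixed frequency
near the root.

The difficulty is timing. The random delay in a remote wire is much longer than
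the period at the root, so it has to be averaged over many branches. But the
branches are not independent, because a junction acts back on its inputs. We
prove that a wall started by increasing boundary conditions stays narrow
(Lemma \ref{narrow}). As a result, the beginning of a wire has finished
switching before its middle starts to switch, and one of the two always blocks
the backward influence.
\end{remark}

\begin{remark}
The use of a majority tree to bring information from infinity comes from
\cite{LT}. Amplification by iterated threshold gates goes back to Moore and
Shannon \cite{MS}, and three-phase frequency tripling and random dithering are
familiar devices in electrical engineering. We also use the preservation of
monotone densities from Peres and Winkler \cite{PW}, the connectivity argument
for cutsets of \cite{BB,Tim}, and a variant of the canonical path bounds in
\cite{BKMP,Mar}. The versions that we need are proved below.
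\end{remark}

Section \ref{sec2} contains estimates for a single wire and a single junction.
In Section \ref{sec3} we construct $G$, control the switching times, and finish
with the proof of Theorem \ref{main}.

\section{Properties of wires and gates}\label{sec2}

All processes are driven by the same clocks. Each site $z$ has a rate one
Poisson clock on $\R$ with independent marks $U$ uniform on $[0,1]$. At a ring,
$\sigma(z)$ becomes $+1$ if
$U\le(1+\exp(-2\beta\sum_{z'\sim z}\sigma(z')))^{-1}$, and $-1$ otherwise. Let
$A$ be a finite set of sites with outer boundary $\partial A$. A
\emph{trajectory} on $A$ is a right-continuous path $(\sigma_t)_{t\in\R}$ of
configurations on $A\cup\partial A$ which follows this rule in $A$. Its values
on $\partial A$ are unrestricted. The rule is monotone:
\begin{itemize}
\item[(M)] if $\sigma\le\sigma'$ on $A$ at time $s$ and on $\partial A$ during
$[s,t)$, then $\sigma\le\sigma'$ on $A$ during $[s,t]$.
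\end{itemize}
Almost surely there are arbitrarily early times at which the marks alone force
all spins in $A$ to be positive. So (M) also holds for $s=-\infty$ with no
initial condition, and the boundary values determine a unique trajectory. For
constant boundary values it is stationary, with the Gibbs measure as its law;
cf.\ \cite{PrW}. All our graphs have degree at most $32$. Counting chains of
successive rings gives the usual finite speed bound: influence from distance
$j$ reaches a given site within time $t$ with probability at most $(32t)^j/j!$.

\subsection{Equilibrium estimates}

Fix $\kappa\ge1$. Let $B$ be a connected graph of degree at most $30$ with at
most $e^{\kappa n}$ vertices, whose cycle space is generated by cycles of length
at most $6$. Between $1$ and $30$ of its vertices are declared \emph{terminals}.
Given heights $h:B\to\{n,n+1\}$, the \emph{slab of order $n$} over $B$ is the
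subgraph
$$\Lambda=\{(x,j):x\in B,\ 1\le j\le h(x)\}$$
of the Cartesian product $B\times\Z$. The sites with a given $x$ form
\emph{column} $x$. Those with a given $j\le n$ form a \emph{row}, which is a
copy of $B$. The cycle space of $\Lambda$ is again generated by cycles of length
at most $6$.

A boundary condition $\xi$ gives a constant sign to each terminal column. The
energy of a configuration is its number of disagreeing edges, and its weight is
$w=e^{-2\beta\,\mathrm{energy}}$. We write $Z^\xi$, $\mu^\xi$ and $\rho^\xi$ for
the partition function, the Gibbs measure and the stationary trajectory. Let
$e(\xi)$ be the least energy of a sign vector on $B$ extending $\xi$. A vertex
is \emph{forced} to a sign with \emph{margin} $g\ge1$ if every extension giving
it the opposite sign has energy at least $e(\xi)+g$.

Throughout this section $C$ denotes constants depending only on $\kappa$, and we
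assume that
$$n\ge\beta\ge C.$$
It is essential that these constants do not depend on $\beta$.

\begin{lemma}\label{peierls}
In a slab of order $n$ the following hold.
\begin{itemize}
\item[(i)] $e^{-2\beta ne(\xi)-Cn}\le Z^\xi/Z^+\le e^{-2\beta ne(\xi)+Cn}$.
\item[(ii)] Under $\mu^+$, a given column contains at least $k$ minus spins with
probability at most $e^{-2\beta k+Cn}$.
\item[(iii)] Let all vertices of $F\subset B$ be forced to $+$ with margin
$g\le8$. Under $\mu^\xi$, the minus cluster of a given site meets at least $8n$
columns of $F$ with probability at most $e^{-2\beta gn+Cn}$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a subset $K$ of a column $x$, and a configuration $\sigma$ which is negative
on $K$. Let $D$ be the union of the minus clusters meeting $K$ or a terminal
column. Let $S$ be the set of sites joined to a positive terminal by a path
avoiding $D$, and let $\gamma$ be its edge boundary. Every edge of $\gamma$
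joins a plus site of $S$ to $D$. Reversing all spins outside $S$ therefore
produces a configuration with plus boundary condition and multiplies the weight
by $e^{2\beta|\gamma|}$. For fixed $\gamma$ this map is injective.

Call two edges adjacent if they lie on a common cycle of length at most $6$, and
let $\gamma'$ be a component of $\gamma$. It meets each such cycle, and hence
every cycle, in an even number of edges. So it is the edge boundary of a set
$S'$. Suppose that $|\gamma'|<n$. Then some row contains no edge of $\gamma'$,
and we may take $S'$ disjoint from that row. Every column meeting $S'$ then
contains an edge of $\gamma'$. Terminal columns contain no such edge, so $S'$
avoids them. Now take an edge of $\gamma'$. Its endpoint in $S$ is joined to a
terminal without crossing $\gamma$, and so lies outside $S'$. The other endpoint
lies in $S'$ together with its minus cluster, which must therefore meet $K$.

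Thus each component either has at least $n$ edges or contains an edge of column
$x$. At most $C^m$ connected sets of $m$ edges contain a given edge. For a large
$C'=C'(\kappa)$, the sum of $e^{-C'|\gamma'|}$ over all possible components is
hence at most $n+1$, and $\sum_\gamma e^{-C'|\gamma|}\le e^{n+1}$. We obtain
\begin{equation}\label{contour}
\sum_{\sigma:\ \sigma_K\equiv-1,\ |\gamma|\ge u}w(\sigma)
\le Z^+e^{-(2\beta-C')u+n+1}.
\end{equation}

Each row contains at least $e(\xi)$ edges of $\gamma$, so $K=\emptyset$ gives
the upper bound in (i). For the lower bound, multiply a configuration with plus
boundary condition by a minimising sign vector. This adds at most $(n+1)e(\xi)$
to the energy. For (ii), each row meeting $K$ contains an edge of $\gamma$; take
$u=k-1$ and sum over the at most $2^{n+1}$ sets $K$ of size $k$. For (iii), let
$K$ be the given site. If one of the $8n$ columns is disjoint from $S$, every
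row contains at least $e(\xi)+g$ edges of $\gamma$. Otherwise each of these
columns contains a vertical edge of $\gamma$. In both cases
$|\gamma|\ge n(e(\xi)+g)$, and we conclude by \eqref{contour} and (i).
\end{proof}

\subsection{Relaxation of wires and gates}

Our base graphs come from trees with edge weights in $\{4,5,6\}$. An edge of
weight $J$ is replaced by $J$ disjoint paths of length three, whose inner
vertices form a \emph{link}. We use three shapes, and give the same names to the
slabs over them.

A \emph{segment} is a path $0,1,\dots,r$ with non-increasing weights and
terminals $0$ and $r$. The direction of increasing labels is \emph{downstream}.
A \emph{wire} is a segment with $r=10\ell$ whose weights are
$$6\text{ on }[0,3\ell],\qquad5\text{ on }[3\ell,6\ell],\qquad
4\text{ on }[6\ell,10\ell].$$
On each wire we mark the vertices $a=\ell$ and $b=5\ell$. A \emph{gate} consists
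of six input wires and one output wire. The downstream ends of the inputs are
identified with the vertex $0$ of the output, called the centre. The terminals
are the seven free ends. A boundary condition on a gate is \emph{untied} if at
least four input terminals have the same sign. The \emph{cell} of a tree vertex
$x$ consists of column $x$ and the columns over the links entering $x$ from
upstream.

A wire whose ends disagree costs at least $4$, and at least $5$ if it has a sign
change in $[0,6\ell]$. This gives the following description.
\begin{itemize}
\item[(F)] In a single wire, or in an input wire of a gate, the tree vertices in
$[0,6\ell]$ are forced to the sign of the terminal $0$. In the output wire they
are forced to the majority sign of the seven terminals.
\end{itemize}

The next lemma says that walls meet no energy barrier on their way downstream.

\begin{lemma}\label{mixing}
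There is $C_*(\kappa)\ge1$ with the following property. Consider a segment with
any boundary condition, or a gate with an untied one, of order $n$, and put
$\tau=e^{C_*(\kappa)n}$. The dynamics started from all plus and from all minus
agree at time $\tau/2$ with probability at least $1-\exp(-e^n)$.
\end{lemma}

\begin{proof}
We start with a general inequality. Let $\mu$ be a positive probability measure
on a finite product $\Omega_1\times\dots\times\Omega_N$, and let $q$ be another
probability measure. Suppose that for all $i$, all $\zeta$, and all $\eta$ in
the support of $q$,
\begin{equation}\label{sweepcond}
q(\eta_{<i})\le K\mu(\eta_{<i}\mid\zeta_{\ge i}),\qquad
\mu(\eta_i\mid\eta_{<i},\zeta_{>i})\ge1/K.
\end{equation}
Then, with $\Var_i$ the conditional variance in coordinate $i$,
\begin{equation}\label{sweep}
\Var_\mu f\le2NK^2\sum_i\mu(\Var_if).
\end{equation}
Indeed, for independent $\zeta\sim\mu$ and $\eta\sim q$,
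$$\Var_\mu f\le\Ee(f(\zeta)-f(\eta))^2
\le N\sum_i\Ee\big(f(\eta_{<i},\zeta_{\ge i})-f(\eta_{\le i},\zeta_{>i})\big)^2,$$
and $q(\eta_{\le i})\mu(\zeta_{\ge i})\le
K^2\mu(\eta_{<i},\zeta_{\ge i})\mu(\eta_i\mid\eta_{<i},\zeta_{>i})$ by
\eqref{sweepcond}.

We apply this to $\mu=\mu^\xi$. The coordinates are the cells, without terminal
columns, listed in downstream order. In a gate we list the six inputs one after
another, then the centre, then the output. Let $\chi$ be the configuration which
gives a segment or an input wire the sign of its terminal $0$, and gives the
centre and the output wire the majority sign of the six inputs. By
Lemma \ref{peierls}(ii) there is $k\ge1$ with $\beta k\le Cn$ such that, with
$\mu^+$-probability at least $1/2$, no column has more than $k$ minus spins. Let
$\omega$ have the law $\mu^+$ conditioned on this event, and let $q$ be the law
of the product $\eta=\chi\omega$.

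Let $A$ be the union of the first $i-1$ cells. Write $w_A^\zeta$ and $Z_A^\zeta$
for the weight of the edges touching $A$ and the corresponding partition
function, with boundary values $\zeta$. Let $\bar\zeta$ equal $\xi$ on the
terminals and $-\chi$ on the rest of $\partial A$. For every configuration
$\sigma$ on $A$, the ratio $w_A^\zeta(\sigma)/w_A^\zeta(\chi)$ is largest when
$\zeta=\bar\zeta$. Moreover, $\chi$ minimises the energy of each row under
$\bar\zeta$. On a component of $A$ without the centre this holds because the
weights are non-increasing. On the component with the centre we also use that
$\chi$ costs at most $2\cdot4+6=14$, while the opposite sign at the centre costs
at least $16$. Applying Lemma \ref{peierls}(i) to the at most six components
gives
$$Z_A^\zeta/w_A^\zeta(\chi)\le Z_A^{\bar\zeta}/w_A^{\bar\zeta}(\chi)\le e^{Cn}Z_A^+.$$
Only boundedly many base edges leave $A$ or disagree in $\chi$, and $\omega$ has
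at most $k$ minus spins in each adjacent column. Therefore
$$\frac{w_A^\zeta(\eta)}{w_A^\zeta(\chi)}\ge e^{-Cn}w_A^+(\omega),\qquad
\frac{\mu^+(\omega_A)}{\mu^+(\sigma_A\equiv1)}\le e^{Cn}w_A^+(\omega).$$
Since $\mu^+(\sigma_A\equiv1)\le1/Z_A^+$ by monotonicity, we get
$$q(\eta_A)\le2\mu^+(\omega_A)\le e^{Cn}w_A^+(\omega)/Z_A^+
\le e^{Cn}\mu(\eta_A\mid\zeta).$$
This is the first condition in \eqref{sweepcond}, with $K=e^{Cn}$. The same
comparison of weights shows that $\chi$ minimises the energy of each row of the
$i$th cell when the earlier cells equal $\chi$, whatever the later cells are. So
$\eta_i$ is within $Ck$ of the minimal energy given $\eta_{<i}$ and
$\zeta_{>i}$. A cell has at most $Cn$ sites, and the second condition follows.

Next apply \eqref{sweep} inside one cell with arbitrary boundary values, taking
single sites in order of height as coordinates, and $q=\mu$. A bounded number of
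edges join the earlier sites to the later ones, so \eqref{sweepcond} holds with
$K=e^{C\beta}\le e^{Cn}$. The two inequalities together bound the spectral gap
of the dynamics from below by $e^{-Cn}$. Also $\log(1/\min\mu)\le e^{Cn}$. By
monotonicity, the extreme copies disagree at time $t$ with probability at most
$2|\Lambda|$ times the worst total variation distance from $\mu$, hence at most
$2|\Lambda|(\min\mu)^{-1}\exp(-te^{-Cn})$. The assertion follows.
\end{proof}

From now on, a wire \emph{of height $n$} has all columns of height $n$, except
that column $0$ may have height $n+1$, and it satisfies
\begin{equation}\label{long}
\ell\in4\Z,\qquad\ell\ge1000\,t_0,\qquad\text{where }t_0=e^{C_*(1)n}.
\end{equation}
For $\ell\le x\le6\ell$, consider the short segment $[x-9n,x+9n]$ of this wire.
It is a slab with $\kappa=1$, so Lemma \ref{mixing} applies to it with
$\tau=t_0$. On cell $x$, define $\pi^\pm_t$ to be the stationary trajectory of
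the short segment with both terminals $\pm$. By (M), every trajectory on the
wire satisfies
$$\pi_t^-\le\sigma_t\le\pi_t^+.$$
We say that cell $x$ is \emph{plus} for $\sigma$ at time $t$ if
$\sigma_t=\pi^+_t$ on that cell, and \emph{minus} if $\sigma_t=\pi_t^-$ there.
By Lemma \ref{peierls}(ii), outside an event of probability $e^{-\beta n+Cn}$,
\begin{equation}\label{majority}
\text{the total spin of column $x$ is positive in $\pi_t^+$ and negative in $\pi_t^-$.}
\end{equation}
In that case the cell cannot be both plus and minus.

\begin{lemma}\label{static}
Suppose that a slab of order $n$ contains the short segment around $x$, and that
all tree vertices of that segment are forced to $+$ with margin $g\le8$. Then
cell $x$ fails to be plus for $\rho^\xi$ at a given time with probability at
most $e^{-2\beta gn+Cn}$. The same holds with the signs reversed.
\end{lemma}

\begin{proof}
Let $z$ be a site of the cell, and let $D$ be the union of the minus clusters
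meeting the two end columns of the short segment. Given $D$, the rest of the
segment has plus boundary conditions. By monotonicity,
$\mu^\xi(\sigma(z)=1)\ge\Pp(\pi_t^+(z)=1)-\mu^\xi(z\in D)$. As
$\rho^\xi\le\pi^+$, the two processes disagree at $z$ with probability at most
$\mu^\xi(z\in D)$. Apply Lemma \ref{peierls}(iii) and sum over $z$.
\end{proof}

\begin{remark}\label{uniform}
Such bounds extend to time intervals. Consider an event depending on the present
values of our processes in at most two cells. After it first occurs, with
probability at least $e^{-Cn}$ no clock in these cells rings for a unit of time.
Integrating over time, we see that for $H\ge1$ it occurs somewhere in $[-H,H]$
with probability at most $He^{Cn}$ times the supremum of its probabilities at
fixed times.
\end{remark}

\subsection{The case of increasing boundary conditions}

In this subsection a wire of height $n$ is attached through its column $0$ to an
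arbitrary finite graph. Column $10\ell$ is frozen to $-1$. Some sites outside
the interior of the wire are boundary sites, each of which switches once from
$-1$ to $+1$ at a deterministic time. Let $L$ be the resulting trajectory. The
following estimates do not depend on the attached graph.

\begin{lemma}\label{narrow}
Let $\ell\le x$ and $x+\ell\le y\le5\ell$. For every $t$,
$$\Pp(\text{for $L$ at time $t$, cell $x$ is not plus and cell $y$ is not minus})
\le e^{-8\beta n+Cn}.$$
\end{lemma}

\begin{proof}
We first observe, as in \cite{PW}, that the density of the law of $L_s$ with
respect to the Gibbs measure for the current boundary values is a decreasing
function. It equals $1$ before the first switch. Between switches it evolves by
the semigroup, by reversibility, and the semigroup preserves decreasing
functions. At a switch it is multiplied by the ratio of the old Gibbs measure to
the new one, which is decreasing.

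Let $A$ be the interior of the wire, and let $w^{+-}$ be the weight on $A$ with
terminals $+$ and $-$. Compare a configuration equal to $\zeta$ on $A$ with the
one equal to $-1$ on $A$ and unchanged elsewhere. The latter has the larger
density, and the ratio of their Gibbs weights is at most
$w^{+-}(\zeta)/w^{+-}(-1)=e^{12\beta n}w^{+-}(\zeta)$. Since $L\ge\rho^{--}$ on
$A$, we also have $\Pp(L_s\equiv-1\text{ on }A)\le1/Z^{--}$. Summing over the
spins outside $A$ gives
\begin{equation}\label{density}
\Pp(L_s=\zeta\text{ on }A)\le e^{12\beta n}w^{+-}(\zeta)/Z^{--}.
\end{equation}

Now cut the wire at $z=x+\ell/2$. Give the segment $[0,z]$ two plus terminals
and the segment $[z,10\ell]$ two minus terminals, and denote their weights,
partition functions and Gibbs measures by $w_j,Z_j,\mu_j$, $j=1,2$. In each row
the spin in column $z$ agrees with one of the two new terminals, and at most six
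edges are affected on the other side. Hence $w^{+-}\le e^{12\beta n}w_1w_2$.
Fixing column $z$ to $-1$ and using spin-flip symmetry gives $Z^{--}\ge Z_1Z_2$.
By \eqref{density}, the joint law of $L_s$ on the interiors of the two segments
is at most
\begin{equation}\label{product}
2^ne^{24\beta n}\,\mu_1\otimes\mu_2.
\end{equation}

Take $s=t-t_0$. Let $X$ be the dynamics on $[x-\ell/4,x+\ell/4]$ with minus
terminals, started from $\zeta$ at time $s$. Let $Y$ be the dynamics on the
short segment around $x$ with plus terminals, started from all plus at time $s$.
Put
$$g_1(\zeta)=\Pp(X_t\not\ge Y_t\text{ on cell }x).$$
If $\zeta=L_s$, then $L_t\ge X_t$ and $Y_t\ge\pi^+_t$ on cell $x$. So $g_1(L_s)$
bounds the conditional probability that this cell is not plus. Define $g_2$ in
the same way at $y$, with the signs reversed. The two events use disjoint sets
of clocks, so the probability in the lemma is at most $\Ee[g_1(L_s)g_2(L_s)]$.

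To estimate $\mu_1(g_1)$, take $\zeta=\rho_s$, where $\rho$ is the stationary
trajectory of $[0,z]$ with plus terminals. On cell $x$ we then have
$X_t=\rho_t=\pi_t^+=Y_t$ outside three events. The first equality fails with
probability at most $Cne^{-\ell/4}$, by finite speed and \eqref{long}. The
second fails with probability at most $e^{-16\beta n+Cn}$ by Lemma \ref{static},
since with two plus terminals the margin is at least $8$. The third fails with
probability at most $\exp(-e^n)$, by Lemma \ref{mixing}. Thus
$\mu_1(g_1)\le e^{-16\beta n+Cn}$, and the same bound holds for $\mu_2(g_2)$.
Together with \eqref{product}, this proves the lemma.
\end{proof}

\begin{corollary}\label{noreturn}
Let $H\ge1$. Outside an event of probability $He^{-\beta n+Cn}$, the following
holds. If cell $b$ is not minus for $L$ at some time $\theta\in[-H,H]$, then
cell $a$ is plus for $L$ throughout $[\theta,H]$.
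\end{corollary}

\begin{proof}
Let $\rho$ be the stationary trajectory of $[0,4\ell]$ with terminals $+$ and
$-$. In this segment the vertices of $[0,3\ell]$ are forced to $+$. By
Remark \ref{uniform} we may assume that, throughout $[-H,H]$, none of the events
of Lemma \ref{narrow} occurs, \eqref{majority} holds at $2\ell$, and cell
$2\ell$ is plus for $\rho$.

At time $\theta$ all cells in $[\ell,4\ell]$ are then plus for $L$. By (M) we
have $\rho\le\pi^+$ on these cells, so $L_\theta\ge\rho_\theta$ there. Suppose
that cell $a=\ell$ first ceases to be plus at a time $t\in(\theta,H]$. By (M),
$L\ge\rho$ strictly between columns $\ell$ and $4\ell$ up to and including time
$t$. So at time $t$ cell $2\ell$ is plus for $L$, and hence not minus. This is
the excluded event with $x=\ell$ and $y=2\ell$.
\end{proof}

\section{Properties of the dynamics on the tree of wires}\label{sec3}

We measure random times in the norm
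$\|X\|=\inf\{u>0:\Ee e^{|X|/u}\le2\}$. It is monotone in $|X|$, and $|X|\le u$
implies $\|X\|\le2u$. A \emph{round} divides a list of numbers into groups of
six and replaces each group by its fourth smallest element.

\begin{lemma}\label{rounds}
For every $\varepsilon>0$ there is $m\ge1$ with the following property. Let
$\|X\|\le1$, and let $V$ be uniform on $[-10,10]$ and independent of $X$. Then
there is a constant $c\in[-5,5]$ such that $m$ rounds applied to $6^m$
independent copies of $X+V-c$ give a variable $X^{(m)}$ with
$\|X^{(m)}\|\le\varepsilon$.
\end{lemma}

\begin{proof}
A round transforms a distribution function by
$\phi(u)=\Pp(\mathrm{Bin}(6,u)\ge4)$. We have $\phi'(u)=60u^3(1-u)^2$,
$\phi(0.5)<0.5$ and $\phi(0.7)>0.7$. So $\phi$ has a unique fixed point
$u_*$ in $(0,1)$, it lies in $(0.5,0.7)$, and the iterates of $\phi$ tend to $0$
below $u_*$ and to $1$ above it.

Let $F$ be the distribution function of $X+V$. Since $\Ee|X|\le1$, we have
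$|F(x)-(x+10)/20|\le1/20$ on $[-10,10]$, so $F(c)=u_*$ for some $c\in[-1,5]$.
Also $F'\ge\Pp(|X|\le4)/20\ge1/30$ on $[-6,6]$. Therefore $X^{(m)}\to0$ in
probability, uniformly in the law of $X$. For $x\ge30$ we have
$\Pp(|X+V-c|\ge x)\le e^{-x/4}\le1/20$. For $u\le1/20$ we have $\phi(u)\le u^2$
and $1-\phi(1-u)\le20u^3\le u^2$. Hence
$\Pp(|X^{(m)}|>x)\le2\exp(-2^{m-2}x)$ for $x\ge30$. It follows that
$\Ee e^{|X^{(m)}|/\varepsilon}\to1$ uniformly.
\end{proof}

We can now fix the constants, none of which depends on $\beta$. Let
$R\ge5000e^{C_*(1)}$ be a multiple of $20$, and put
$$\ell_n=R^n/5,\qquad\kappa=\log(200R^2),\qquad\tau_n=e^{C_*(\kappa)n},\qquad
\Delta_n=2^n\tau_n.$$
Choose $p\ge1$ with $Q:=3^p\ge2\Delta_1$. Take $m$ from Lemma \ref{rounds} with
$\varepsilon=(2\cdot6^p\Delta_1)^{-1}$, and put $M=p+m$. From here on $C$
denotes absolute constants.

Number the generations of the rooted $6$-ary tree by $k=1,2,\dots$, and call
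$n=\lceil k/M\rceil$ the \emph{level} of generation $k$. Give each vertex $v$ of
level $n$ a wire of height $n$ with $\ell=\ell_n$. Identify its column $0$ with
the downstream end columns of the wires of its six children. This defines $G$.
Condition \eqref{long} holds, and the wires of $v$ and its children form a gate
of order $n$ with the above $\kappa$.

Let us check that $G$ is a subgraph of $\Z^{d_0}$ for $d_0=12M+43$. Take
coordinate vectors $e_{i,j},e'_{i,j}$ with $i\le M$ and $j\le6$. Suppose that
$v$ is a $j$th child (with $j=1$ for the root) in generation $(n-1)M+i$.
Starting from its downstream end, let the path underlying its wire make $R^n$
steps along $e_{i,j}$ and then $R^n$ steps along $e'_{i,j}$. The sum of the
coordinates of a point determines its generation and its position on the path.
On the first leg, the base $R$ digits of the primed coordinates identify the
ancestors of $v$, and the unprimed coordinates then give $j$. On the second leg,
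the unprimed digits identify $v$. So the weighted tree is embedded injectively.
Colour its edges properly with seven colours, and take $42$ further coordinate
vectors $f_{i,j}$. Replace an edge $xy$ of colour $i$ and weight $J$ by the
paths $x,\ x+f_{i,j},\ y+f_{i,j},\ y$ for $j\le J$. The last coordinate carries
the columns.

Next we describe the boundary conditions. The first $p$ generations of each
level are called \emph{tripling}, and the other $m$ are called \emph{averaging}.
Fix $T_1\in[1,Q)$. Put $T_{k+1}=3T_k$ if generation $k$ is tripling, and
$T_{k+1}=T_k$ otherwise. Then $Q^{n-1}\le T_k\le Q^{n+1}$ on level $n$. Fix a
large $N$, let $k_*$ be the first generation of level $N$, and remove all later
generations. The vertices of generation $k_*$ are the \emph{leaves}. All
estimates below are uniform in $N$ and $T_1$.

Each vertex $u$ has a delay $\delta_u$. The children of a tripling vertex of
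generation $k$ have the delays
$$0,\ 0,\ 2T_k,\ 2T_k,\ -2T_k,\ -2T_k.$$
If $u$ is in the first generation of level $n+1$, then
$\delta_u=\Delta_{n+1}(V_u-c_n)$. Here the $V_u$ are uniform on $[-10,10]$ and
independent of each other and of the clocks, and the constants $c_n\in[-5,5]$
will be chosen below. All other delays are zero.

Let $G_v$ consist of the wires of $v$ and of its descendants. For a leaf $o$ of
$G_v$, let $D_{v,o}$ be the sum of the delays on the path from $v$ to $o$,
excluding $v$. We prescribe the spins on column $0$ of each leaf in one of two
ways:
\begin{itemize}
\item the \emph{step input} is $-1$ for $t<D_{v,o}$ and $+1$ for $t\ge D_{v,o}$;
\item the \emph{periodic input} is $(-1)^{\lfloor(t-D_{v,o})/T_{k_*}\rfloor}$.
\end{itemize}
A \emph{step} or \emph{periodic trajectory for $v$} is a trajectory on $G_v$
with that input and with arbitrary values on the downstream end column of $v$.
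Let $L^v$ be the step trajectory for which this column is frozen to $-1$. If $u$
is a child of $v$, the restriction to $G_u$ of a trajectory for $v$ is a
trajectory of the same kind for $u$, once the origin of time is moved to
$\delta_u$. When working with $v$, we always compute the objects belonging to
$u$ from the clocks shifted in this way.

The switching times are defined recursively. Let $\theta_v^*=0$ if $v$ is a
leaf. Otherwise let $\theta_v^*$ be the fourth smallest of the numbers
$\delta_u+\theta_u$ over the children $u$ of $v$. For $v$ of level $n$, put
\begin{equation}\label{theta}
\theta_v=\inf\{t\ge\theta_v^*:\text{cell $b$ of $v$ is not minus for $L^v$ at time $t$}\}
\wedge(\theta^*_v+\tau_n).
\end{equation}
This depends only on the clocks and delays inside $G_v$. The clocks are
invariant under time shifts. So within a generation the $\theta_u$ are
independent, identically distributed, and independent of the $\delta_u$.

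\begin{lemma}\label{jitter}
The constants $c_n$ can be chosen so that $\|\theta_v\|\le C\Delta_n$ for all
$v$ of level $n\ge C$.
\end{lemma}

\begin{proof}
We show by downward induction that $\|\theta_v\|\le\Delta_n$ in the first
generation of level $n$. For leaves, $0\le\theta_v\le\tau_N$. Given the bound at
level $n+1$, choose $c_n$ by Lemma \ref{rounds} for $X=\theta_u/\Delta_{n+1}$.
By \eqref{theta}, each averaging generation performs a round and adds a number
in $[0,\tau_n]$. Order statistics are $1$-Lipschitz for the maximum norm. After
the $m$ averaging generations, the norm is therefore at most
$\varepsilon\Delta_{n+1}+2m\tau_n$.

At a tripling vertex the fourth smallest delay is $0$, so
$|\theta_v|\le\max_u|\theta_u|+\tau_n$ and
$\|\theta_v\|\le6\|\theta_u\|+2\tau_n$. After $p$ such steps the norm is at most
$$6^p(\varepsilon\Delta_{n+1}+2M\tau_n)=\big(\tfrac12+2M6^p2^{-n}\big)\Delta_n
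\le\Delta_n$$
for large $n$. For the intermediate averaging generations it suffices to use
$|\theta_v|\le\max_u|\delta_u+\theta_u|+\tau_n$ at most $m$ times.
\end{proof}

Since $T_k\ge2^n\Delta_n/Q$ on level $n$, for all large $n$ we have
\begin{equation}\label{small}
\tau_n+15\Delta_{n+1}\le T_k/200,\qquad
\Pp(|\theta_v|>T_k/200)\le e^{-n^2}.
\end{equation}
The following proposition is the main step. It shows that the signal in cell $a$
does not depend on anything that happens downstream of the wire.

\begin{proposition}\label{signal}
There is $\beta_0$ such that the following holds for $\beta\ge\beta_0$. Let $v$
be of generation $k\le k_*$ and level $n\ge n_0(\beta)$, and put $T=T_k$. With
probability at least $1-2^{-n}$, the wire of $v$ has these properties.
\begin{itemize}
\item[(a)] $|\theta_v|\le T/100$. For $L^v$, cell $a$ is minus during
$[-kT,-T/100]$ and plus during $[\theta_v,kT]$.
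\item[(b)] For every step trajectory, cell $b$ is minus during $[-kT,\theta_v)$.
\item[(c)] On cell $a$, every step trajectory agrees with $L^v$ during
$[-kT,kT]$, and every periodic trajectory agrees with $L^v$ during
$[-0.99T,0.99T]$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\alpha_k$ be the probability of failure, with $\alpha_{k_*+1}=0$. We will
show that
\begin{equation}\label{recursion}
\alpha_k\le18\alpha_{k+1}+e^{-\beta n+Cn}
\end{equation}
whenever $n\ge\beta$ is large. Then
$\alpha_k\le\sum_{j\ge n}M18^{Mj}e^{-(\beta-C)j}\le2^{-n}$ if $\beta_0$ is large
enough.

Write $L=L^v$, $\tau=\tau_n$ and $H=(k+1)T$. Suppose first that $v$ is not a
leaf, and that (a)--(c) hold for its six children. In the time scale of $v$,
these statements cover $[-kT-T/2,kT+T/2]$ for step trajectories and
$[-0.9T,0.9T]$ for periodic ones. Indeed, either $|\delta_u|\le T/200$ and
$T_{k+1}=T$, or $|\delta_u|\le2T$ and $T_{k+1}=3T$.

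Let $\rho^{\xi,\pm}$ be the stationary trajectory of the gate of $v$ with input
signs $\xi\in\{\pm\}^6$ and output terminal $\pm$. Let $\hat\rho$ be that of the
wire of $v$ alone, with terminals $-$ upstream and $+$ downstream. We use
Section \ref{sec2}, conditionally on the delays, together with \eqref{small}.
After discarding an event of probability $e^{-\beta n+Cn}$, we may assume the
following during $[-H,H]$.
\begin{itemize}
\item We have $|\theta_v|\le T/200$, \eqref{majority} holds at $b$, and the
conclusion of Corollary \ref{noreturn} holds for $L$.
\item For all $\rho^{\xi,\pm}$ and for $\hat\rho$, the cells $a$, $b$ and $b+1$
of each wire are plus or minus as prescribed by (F).
\item For the untied gates and for the wire, the extreme copies started at any
integer time agree after time $\tau/2$.
\end{itemize}
The last property yields a comparison principle for $\rho=\hat\rho$ and for
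$\rho=\rho^{\xi,\pm}$ with $\xi$ untied.
\begin{itemize}
\item[(C)] Let $A$ be a set of non-terminal sites. If a trajectory satisfies
$\sigma\le\rho$ on $\partial A$ during $[s,t]\subset[-H,H]$, then
$\sigma\le\rho$ on $A$ during $[s+\tau,t]$. The same holds for $\ge$.
\end{itemize}
Indeed, the copy started from all plus at time $\lceil s\rceil$ dominates
$\rho$, hence dominates $\sigma$ on $A$ by (M), and it equals $\rho$ from time
$s+\tau$ on.

Let $A_a$ and $A_b$ be the sets of non-terminal sites of the gate strictly
downstream of the six input columns $a$ and $b$, respectively. Let $A'$ be the
part of $A_a$ strictly upstream of the output column $b+1$. Let $A''$ be the
part of the output wire strictly between columns $b$ and $10\ell$. Below,
$\sigma$ is any step or periodic trajectory for $v$, possibly $L$ itself.

\emph{Step 1: early times.} If $v$ is tripling, let $\xi^0$ be $+$ at the two
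children with delay $-2T$ and $-$ at the others. If $v$ is averaging, let
$\xi^0\equiv-$. By (a) and (c) for the children, cell $a$ of each input with
$\xi^0=-$ is minus for $\sigma$ during $[-0.9T,-T/4]$. For a step trajectory
this holds during $[-kT-T/2,-T/4]$. On the other inputs, cell $a$ is plus for
$\rho^{\xi^0,+}$. Thus $\sigma\le\rho^{\xi^0,+}$ on $\partial A_a$ at these
times. By (C), the output cells $a$, $b$ and $b+1$ are minus for $\sigma$ during
$[-0.8T,-T/4]$, and during $[-kT,-T/4]$ for a step trajectory.

\emph{Step 2: loss of memory.} During $[-0.9T,-T/4]$, cell $a$ of each input
with $\xi^0=+$ is plus for $\sigma$. So $\sigma=\rho^{\xi^0,-}$ on all six input
columns $a$. By Step 1, during $[-0.8T,-T/4]$ we also have
$\sigma=\rho^{\xi^0,-}$ on the output column $b+1$ and $\sigma\le\hat\rho$ on
the output column $b$. Applying (C), we find that at time $-T/2$
\begin{equation}\label{initial}
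L=\rho^{\xi^0,-}\le\sigma\ \text{ on }A_a,\qquad
\sigma=L\ \text{ on }A',\qquad\sigma\le\hat\rho\ \text{ on }A''.
\end{equation}

\emph{Step 3: three inputs do not switch the gate.} Let $\xi^1$ be $-$ at the
three children with the largest values of $\delta_u+\theta_u$, and $+$ at the
others. Children with delay $-2T$ have the smallest values, so $\xi^1\ge\xi^0$.
By \eqref{initial}, $L\le\rho^{\xi^1,-}$ on $A_b$ at time $-T/2$. By (b), cell
$b$ of the three latest children is minus for $L$ during $[-T/2,\theta_v^*)$.
Cell $b$ of the other three is plus for $\rho^{\xi^1,-}$. Hence (M) gives
$L\le\rho^{\xi^1,-}$ on $A_b$ up to time $\theta_v^*$. Four of the seven
terminals of $\rho^{\xi^1,-}$ are negative, so the output cells $a$ and $b$ are
minus for $L$ during $[-T/2,\theta_v^*]$. By \eqref{theta}, cell $b$ stays minus
before $\theta_v$. Note that $\theta_v^*\ge\theta_v-\tau\ge-T/100$.

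\emph{Step 4: four inputs do.} Let $\xi^2$ be $+$ at the four children with the
smallest values of $\delta_u+\theta_u$, and $-$ at the others. Their cells $a$
are plus for $L$ during $[\theta_v^*,\theta_v^*+\tau]$, so
$L\ge\rho^{\xi^2,-}$ on $\partial A_a$ at these times. By (C), the output cell
$b$ is plus for $L$ at time $\theta_v^*+\tau$, and hence not minus. So the
infimum in \eqref{theta} is attained by that time, and cell $b$ is not minus at
time $\theta_v$. By Corollary \ref{noreturn}, cell $a$ is plus for $L$ during
$[\theta_v,kT]$. With Steps 1 and 3, this proves (a).

\emph{Step 5: the downstream end has no influence.} Put $t_1=kT$ for a step
trajectory and $t_1=T/2$ for a periodic one. By (c) for the children, $\sigma=L$
on the input columns $a$ during $[-T/2,t_1]$. Suppose that $\sigma=L$ on $A'$
during $[-T/2,t)$, where $t\le\theta_v$. Then the output cell $b$ is minus for
both during this interval. By \eqref{initial} and (M), both stay below
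$\hat\rho$ on $A''$, so cell $b+1$ is minus for both. They therefore have the
same values on $\partial A'$, and an update at time $t$ preserves their
agreement on $A'$. By induction over the rings of the clocks, $\sigma=L$ on $A'$
during $[-T/2,\theta_v]$.

Moreover, \eqref{initial} and (M) give $\sigma\ge L$ on $A_a$ during
$[-T/2,t_1]$. From time $\theta_v$ on, cell $a$ is plus for $L$, and hence also
for $\sigma$. Together with Step 1, this proves (b) and (c), except that
periodic trajectories are so far covered only during $[-T/2,T/2]$.

If $v$ is a leaf, the same five steps apply with the gate replaced by the wire
and the input columns replaced by column $0$. In this case $\xi^0=\xi^1=-$ and
$\xi^2=+$, and the required properties of the input hold by definition.

\emph{Step 6: symmetry.} Write $T_{k_*}=3^hT$. The contribution of the tripling
vertices to $D_{v,o}$ is $2T\sum_{i<h}\iota_i3^i$, where
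$\iota_i\in\{-1,0,1\}$ records the choice at the $(i+1)$st tripling vertex on
the path from $v$ to $o$. For $j\in\Z$, consider the map
\begin{equation}\label{symmetry}
\sigma_t\longmapsto(-1)^j\sigma_{t+jT}.
\end{equation}
It produces a trajectory for the shifted clocks, with each mark $U$ replaced by
$1-U$ if $j$ is odd. For odd $j$ it exchanges plus and minus cells. It turns the
periodic input into the periodic input with every $D_{v,o}$ increased by
$j(3^h-1)T$, which is a multiple of $2T$. The periodic input depends on
$D_{v,o}$ only modulo $2T3^h$. Adding a fixed integer to $\sum_i\iota_i3^i$
modulo $3^h$ permutes the values of each digit in a way that depends only on the
earlier digits. It is therefore realised by an automorphism of $G_v$ fixing the
wire of $v$. This automorphism preserves the joint law of the clocks and the
$V_u$.

Consequently, what we have proved about periodic trajectories holds with the
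same probability after applying \eqref{symmetry}. Taking $j=1$ and $j=-1$, we
find that for every periodic trajectory cell $a$ is plus during $[T/2,0.99T]$
and minus during $[-0.99T,-T/2]$. By (a) the same is true for $L$, which
completes (c). We have used three events, each failing with probability at most
$6\alpha_{k+1}+e^{-\beta n+Cn}$. This proves \eqref{recursion}.
\end{proof}

It remains to let $N$ tend to infinity.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\beta\ge\beta_0$. Every large $T$ can be written as $T_1Q^{n-1}$ with
$T_1\in[1,Q)$ and $n$ large. Fix $v$ in the first generation $k$ of level $n$,
so that $T_k=T$. Let $f\in\{-1,0,1\}$ be the sign of the total spin in column
$a$ of $v$.

For $N>n$, consider the graph cut off at generation $k_*$. Impose the periodic
input for $v$ on the leaves below $v$, and $+1$ on the other leaves, and let
$\sigma$ be the resulting trajectory. Its law is periodic in time with period
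$2T_{k_*}$, and its restriction to $G_v$ is a periodic trajectory for $v$. By
Proposition \ref{signal}, \eqref{majority} and the symmetry \eqref{symmetry}, if
$n$ is large then
\begin{equation}\label{oscillation}
\Pp\big(f(\sigma_t)=(-1)^j\big)\ge0.99
\quad\text{for all }j\in\Z\text{ and }t\in[(j+0.01)T,(j+0.99)T].
\end{equation}

Let $\nu_N$ be the average of the laws of $\sigma_{2iT}$ over
$0\le i<T_{k_*}/T$, with all spins beyond the cut-off set to $+1$. Let $\nu$ be
a weak limit point as $N\to\infty$. For a fixed local function $g$ and a fixed
$t\ge0$, finite speed shows that $\nu_N(P_tg)$ differs by $o(1)$ from the
average of $\Ee g(\sigma_{2iT+t})$. For $t=2T$ this average equals $\nu_N(g)$,
by periodicity. Since $P_tg$ is continuous, we obtain $\nu P_{2T}=\nu$. In the
same way, \eqref{oscillation} holds for $j\ge0$ for the process on $G$ started
from $\nu$. In particular $\nu(P_{T/2}f)>0>\nu(P_{3T/2}f)$, so $\nu P_T\ne\nu$.

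The time average $\bar\nu$ is stationary. For a proportion $0.98$ of the times
$t\in[0,2T]$, the process started from $\nu$ satisfies
$f(\sigma_t)f(\sigma_{t+T})=-1$ with probability at least $0.98$. Hence
$\bar\nu(fP_Tf)\le1-2(0.98)^2<-9/10$, which is \eqref{negative}. On the other
hand, a reversible measure $\mu$ satisfies
$\mu(fP_Tf)=\mu\big((P_{T/2}f)^2\big)\ge0$. So $\bar\nu$ is not reversible, and
therefore it is not a Gibbs measure.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} E. Babson and I. Benjamini, Cut sets and normed cohomology with
applications to percolation, \emph{Proc. Amer. Math. Soc.} \textbf{127} (1999),
589--597.
\bibitem{BKMP} N. Berger, C. Kenyon, E. Mossel and Y. Peres, Glauber dynamics on
trees and hyperbolic graphs, \emph{Probab. Theory Related Fields} \textbf{131}
(2005), 311--340.
\bibitem{Hol} R. Holley, Free energy in a Markovian model of a lattice spin
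system, \emph{Comm. Math. Phys.} \textbf{23} (1971), 87--99.
\bibitem{HS} R. A. Holley and D. W. Stroock, In one and two dimensions, every
stationary measure for a stochastic Ising model is a Gibbs state, \emph{Comm.
Math. Phys.} \textbf{55} (1977), 37--45.
\bibitem{JKo} B. Jahnel and J. K\"oppl, On the long-time behaviour of reversible
interacting particle systems in one and two dimensions, arXiv:2303.10640.
\bibitem{JKu} B. Jahnel and C. K\"ulske, A class of nonergodic interacting
particle systems with unique invariant measure, \emph{Ann. Appl. Probab.}
\textbf{24} (2014), 2595--2643.
\bibitem{LT} P. Lammers and F. Toninelli, Non-reversible stationary states for
majority voter and Ising dynamics on trees, arXiv:2211.01033.
\bibitem{Lig} T. M. Liggett, \emph{Interacting Particle Systems}, Springer, New
York, 1985.
\bibitem{MT} I. Marcovici and S. Taati, Positive-rate PCA and IPS with
stationary Bernoulli measures are rapidly forgetful, arXiv:2605.16904.
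\bibitem{Mar} F. Martinelli, Lectures on Glauber dynamics for discrete spin
models, in \emph{Lecture Notes in Math.} \textbf{1717}, Springer, 1999, 93--191.
\bibitem{MS} E. F. Moore and C. E. Shannon, Reliable circuits using less
reliable relays, \emph{J. Franklin Inst.} \textbf{262} (1956), 191--208.
\bibitem{PW} Y. Peres and P. Winkler, Can extra updates delay mixing?,
\emph{Comm. Math. Phys.} \textbf{323} (2013), 1007--1016.
\bibitem{PrW} J. G. Propp and D. B. Wilson, Exact sampling with coupled Markov
chains and applications to statistical mechanics, \emph{Random Structures
Algorithms} \textbf{9} (1996), 223--252.
\bibitem{Tim} \'A. Tim\'ar, Boundary-connectivity via graph theory, \emph{Proc.
Amer. Math. Soc.} \textbf{141} (2013), 475--480.
\end{thebibliography}
\end{document}
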